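# Ground state selection for the cubic Schrödinger equation with a generic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic nonlinear Schrödinger equation on $\mathbb R^3$ with a potential having any number of bound states. We prove that the nonlinear Fermi golden rule holds, at every required order, for an open dense set of Schwartz potentials. For each such potential, we prove that an open dense set of small $H^1$ data converges to a nonzero nonlinear ground state plus free radiation.

## 1. Introduction

Let $V\in\mathcal S(\mathbb R^3;\mathbb R)$ and $H=-\Delta+V$. We study
$$
iu_t=Hu+\sigma|u|^2u,\qquad \sigma=\pm1. \tag{1}
$$
Suppose that $H$ has simple eigenvalues $\omega_1<\dots<\omega_N<0$, with real normalized eigenfunctions $\phi_j$. Each generates a branch of standing waves $Q_j(\rho)=\rho\phi_j+O(\rho^3)$. The principle of *ground state selection* asserts that a generic small solution relaxes to the first branch.

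### Previous results

The relaxation mechanism is Sigal's nonlinear Fermi golden rule (FGR) [Si]. For $N=1$, small $H^1$ solutions split into a possibly zero ground state and radiation [GNT]. For $N=2$, $2\omega_2>\omega_1$ and localized data, ground state selection was developed by Soffer–Weinstein [SW2] and Tsai–Yau [TY]. Under $2\omega_2>\omega_1$, results for more eigenvalues cover data near ground states or the first excited states [Ts, NPT]. Gang [Ga] allows resonances among the eigenvalues for data near the ground state.

The strongest general result is due to Cuccagna and Maeda [CM1, CM2, CM3]. For any $N$, **assuming** the FGR, every small $H^1$ solution splits into **some** standing wave, possibly zero, and radiation. They also prove that excited states are orbitally unstable. This leaves two problems.

1. *Is the FGR generic?* This is conjectured in [CM1]; see also [CM4]. The known arguments at arbitrary order vary higher Taylor coefficients of the nonlinearity [BC, CM2], so they do not apply to (1).
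2. *Is the ground state generically selected?* Orbital instability does not prevent excited states, or zero, from attracting an open set of data.

We answer both questions affirmatively.

### Statement of results

We define the FGR for any smooth real nonlinearity $g(|u|^2)u$ with $g(0)=0$. Put $g_p=g^{(p)}(0)/p!$.

For $n\in\mathbb Z^N$, write $|n|=(|n_k|)_k$, $\|n\|=\sum|n_k|$ and $E_n=n\cdot\omega$. Write $m\prec n$ if $|m|\le|n|$ componentwise and $|m|\ne|n|$. Let $\mathcal I=\{n:\sum n_k=1\}$, and call $n\in\mathcal I$ *resonant* if $E_n>0$.

* **(H1)** Zero is neither an eigenvalue nor a resonance of $H$, and all eigenvalues are simple.
* **(H2)** If $N\ge2$ and $d$ is the least gap between eigenvalues, there is an integer $K>3+2|\omega_1|/d$ such that $E_n\neq0$ for $0<\|n\|\le4K$. For $N=1$ we set $K=1$.

Under these hypotheses,
$$
n\in\mathcal I,\ N\ge 2,\ \|n\|\ge K\quad\Longrightarrow\quad m\prec n\text{ for some resonant }m. \tag{2}
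$$
Indeed, list the indices of $n$ with multiplicities $|n_k|$ as $k_1\le\dots\le k_{2p+1}$. None occurs more than $p+1$ times. Hence $m=e_{k_{p+1}}+\sum_{i=1}^{p-1}(e_{k_{i+p+1}}-e_{k_i})$ has $E_m\ge\omega_1+(p-1)d>0$.

Let $\mathcal I_0$ be the finite set of $n\in\mathcal I$ with no resonant $m\prec n$, and let $\mathcal R$ be the set of its resonant elements. Put $\psi_{e_k}=\phi_k$ and $G_{e_k}=0$. For the other $n\in\mathcal I_0$, define
$$
G_n=\sum_{p\ge1}g_p\sum\psi_{n^1}\cdots\psi_{n^{2p+1}},\qquad \psi_n=-(H-E_n-i0)^{-1}G_n. \tag{3}
$$
The inner sum runs over $n^i\in\mathcal I$ with $n^1-n^2+\dots+n^{2p+1}=n$ and $\sum|n^i|=|n|$. These $n^i$ are nonresonant elements of $\mathcal I_0$, so $G_n$ is a real Schwartz function. The FGR of [CM2] is the following condition.

* **(H3)** $\Gamma_m:=\operatorname{Im}\int G_m(H-E_m-i0)^{-1}G_m>0$ for every $m\in\mathcal R$.

Call $V$ *admissible* if (H1)–(H3) hold. If $N=0$, only (H1) is required.

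**Theorem A.** *Fix $g$ with $g'(0)\ne0$. The admissible potentials form an open dense subset of $\mathcal S(\mathbb R^3;\mathbb R)$.*

**Theorem B.** *Let $V$ be admissible for (1), with $N\ge1$. For small $\delta>0$, the following holds in $\mathcal B_\delta=\{\|u_0\|_{H^1}<\delta\}$.*

*(i) For each $u_0$ there are $j$, $\rho\ge0$, $\eta_+\in H^1$ and a real function $\theta$ such that*
$$
\|u(t)-e^{i\theta(t)}Q_j(\rho)-e^{it\Delta}\eta_+\|_{H^1}\to0\qquad(t\to+\infty).
$$

*(ii) The data for which $j=1$ and $\rho>0$ form an open dense subset of $\mathcal B_\delta$.*

The new results are Theorem A and Theorem B(ii). Part (i) is essentially the theorem of Cuccagna and Maeda, and follows quickly from the estimates needed for (ii). Theorem A makes it unconditional for generic potentials. Density in (ii) refers to the $H^1$ topology. We make no claim about weighted norms or non-admissible potentials.

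For Theorem A, we add a distant point scatterer to $V$. The resulting variation of the radiation amplitude is the Laplace transform of a measure with an atom at an exposed point of its support, so it cannot vanish.

For Theorem B(ii), the main difficulty is an excited state with no linear instability, which solutions can approach very slowly. We send in a small, late wave and use a degree argument to find a nearby solution that converges quickly. That solution can then be destabilized.

We use the refined profiles and modulation identity of [CM2, CM3]. Our balance law is a version of the master equations of [SW2]. The complex exponentials in Section 2 are in the spirit of [BPS], and the shooting in Section 6 is Ważewski's method, used for example in [CMM].

## 2. Proof of Theorem A

Admissibility is open, by perturbation theory and continuity of the limiting resolvent at positive energies [Ag].

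Condition (H1) is dense by standard arguments. Zero is regular for $-\Delta+\lambda V$ outside a discrete set of $\lambda$. A multiple eigenvalue splits under some perturbation, since orthonormal real eigenfunctions cannot satisfy both $\phi^2=\phi'^2$ and $\phi\phi'=0$.

It therefore suffices to approximate a potential $V\in C_c^\infty$ satisfying (H1). Let $B$ denote a large closed ball centered at $0$ and containing its support.

### 2.1. Far fields

Put $\mu_n=\sqrt{-E_n}$, interpreted as $-i\sqrt{E_n}$ for resonant $n$, and let $R_\mu(x)=e^{-\mu|x|}/(4\pi|x|)$. For $n=e_k$, and for all $n\in\mathcal I_0$ once (H2) holds,
$$
\psi_n=R_{\mu_n}*F_n,\qquad F_n=-V\psi_n-G_n .
$$
In each term of (3) we have $\mu_n^2=\sum\pm\mu_{n^i}^2$. Therefore
$$
\sum_i\mu_{n^i}>\operatorname{Re}\mu_n. \tag{4}
$$
By induction, $\psi_n=O(e^{-\lambda|x|})$ for every $\lambda<\operatorname{Re}\mu_n$, while $F_n=O(e^{-\lambda|x|})$ for some $\lambda>\operatorname{Re}\mu_n$. Thus
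$$
a_n(\theta)=\int e^{\mu_n\theta\cdot x}F_n(x)\,dx
$$
is real analytic on $S^2$, and
$$
\psi_n(r\theta)=\frac{e^{-\mu_nr}}{4\pi r}\big(a_n(\theta)+o(1)\big). \tag{5}
$$
For $m\in\mathcal R$, $a_m$ is a nonzero multiple of the distorted Fourier transform of $G_m$ on the energy sphere. So $\Gamma_m>0$ exactly when $a_m\not\equiv0$.

We have $a_{e_k}\not\equiv0$. Otherwise separation of variables gives $\phi_k=0$ outside $B$, contradicting unique continuation. By (5), the functions $\phi_k^2$ are linearly independent, and hence independent on $B$ if $B$ is large.

The variation of $\omega_k$ in the direction $W$ is $\int W\phi_k^2$. Thus $V\mapsto\omega$ is a submersion along a finite-dimensional subspace of $C_c^\infty$. In particular, we may assume (H2). We use only perturbations small enough to preserve (H1), (H2), $\mathcal I_0$ and $\mathcal R$.

### 2.2. A distant point scatterer

**Lemma 1.** *Let $n\in\mathcal I_0$ and $\|n\|\ge3$. Suppose $\psi_n(x_0)\ne0$ for some $x_0\notin B$. Then there is a real $W\in C_c^\infty$ such that $a_n\not\equiv0$ for the potential $V+\epsilon W$, for all small $\epsilon\ne0$.*

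*Proof.* It suffices to make the first variation $\dot a_n$ nonzero. Restrict to $W$ with $\int W\phi_k^2=0$ for all $k$, so that all energies are stationary. Differentiation gives
$$
(H-E_l)\dot\psi_l=-W\psi_l-\dot G_l,\qquad \dot\psi_l=R_{\mu_l}*\dot F_l,\qquad \dot F_l=-W\psi_l-V\dot\psi_l-\dot G_l, \tag{6}
$$
with $\dot\phi_k\perp\phi_k$, and $\dot a_n=\int e^{\mu_n\theta\cdot x}\dot F_n$.

These formulas extend continuously to $W\in H^{-2}$ with support in a fixed ball. Indeed, $\dot\psi_l$ is continuous in $W$ with values in $e^{-\lambda|x|}L^2$ for $\lambda<\mu_l$ if $l$ is nonresonant, and in $L^2_{\rm loc}$ otherwise. The term $\dot G_l$ is controlled by (4).

We may therefore take $W=\delta_{x_0}+W'$, where $W'\in C_c^\infty(B)$ enforces the constraints. Mollifying $\delta_{x_0}$ and adjusting $W'$ then gives a smooth perturbation.

Let $p_t$ be the heat kernel. For a bounded Borel set $A$, $\mu>0$ and $q\in\{1,\infty\}$, let $\mathcal M^q(A,\mu)$ be the linear span of the functions
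$$
f(x)=\int_{A\times(0,\infty)}p_t(x-y)\,d\nu(y,t),\qquad \nu\ge0,
$$
such that $e^{\lambda|x|}f\in L^q$ for all $\lambda<\mu$. These classes have three properties.

(a) Convolution with $R_\mu=\int_0^\infty e^{-t\mu^2}p_t\,dt$ preserves $\mathcal M^q(A,\mu)$. It maps finite measures on $A$ into $\mathcal M^1(A,\mu)$, and bounded functions on $A$ into $\mathcal M^\infty(A,\mu)$.

(b) We have
$$
p_t(x-y)\,p_{t'}(x-y')=p_{t+t'}(y-y')\;p_{\frac{tt'}{t+t'}}\Big(x-\frac{t'y+ty'}{t+t'}\Big).
$$
Hence $\mathcal M^q(A,\mu)\cdot\mathcal M^\infty(A',\mu')\subset\mathcal M^q(A'',\mu+\mu')$ whenever $A''$ contains all points $(1-\tau)y+\tau y'$ with $y\in A$, $y'\in A'$ and $0<\tau<1$.

(c) If $f\in\mathcal M^1(A,\mu)$ and $\mu>\operatorname{Re}\mu_n$, then $\int e^{\mu_n\theta\cdot x}f=\int e^{\mu_n\theta\cdot y}\,d\nu'(y)$ for a finite measure $\nu'$ on $A$, independent of $\theta$. One takes $\nu'=\int e^{t\mu_n^2}\nu(\cdot,dt)$, which is finite by Tonelli's theorem.

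Let $C$ be the convex hull of $B\cup\{x_0\}$. By (a), (b), (4), (6) and induction, every $l\in\mathcal I$ with $l\prec n$ satisfies
$$
\psi_l\in\mathcal M^\infty(B,\mu_l),\qquad \dot\psi_l\in\mathcal M^1(C,\mu_l).
$$
Each term of $\dot G_n$ contains an undifferentiated factor. By (b), $\dot G_n\in\mathcal M^1(C\setminus\{x_0\},\mu)$ for some $\mu>\operatorname{Re}\mu_n$. Now (6) and (c) give
$$
\dot a_n(\theta)=-\psi_n(x_0)e^{\mu_n\theta\cdot x_0}+\int_{C\setminus\{x_0\}}e^{\mu_n\theta\cdot y}\,d\tilde\nu(y) \tag{7}
$$
with a finite complex measure $\tilde\nu$.

Suppose (7) vanishes on $S^2$. By analytic continuation it vanishes at $\theta=e\cosh\tau+ie'\sinh\tau$ for any orthonormal pair $e,e'$. Take $e=x_0/|x_0|$ if $\mu_n>0$, and $e'=x_0/|x_0|$ otherwise. Then $\operatorname{Re}(\mu_n\theta)$ tends to infinity in the direction of $x_0$ as $\tau\to\infty$.

We have $(y-x_0)\cdot x_0<0$ on $C\setminus\{x_0\}$. Divide (7) by $e^{\mu_n\theta\cdot x_0}$ and apply dominated convergence. This gives $\psi_n(x_0)=0$, a contradiction. ∎

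### 2.3. Induction

We arrange $a_n\not\equiv0$ for each $n\in\mathcal I_0$, in order of increasing $\|n\|$. Conditions already obtained persist under small perturbations supported in any fixed ball. The case $\|n\|=1$ was proved above.

At the step for $n$, first perturb $V$ so that the numbers $\mu_l$, for nonresonant $l\in\mathcal I_0$, are linearly independent over $\mathbb Q$. This is possible because the forms $l\cdot\omega$ are pairwise nonproportional. Their square roots have distinct branch points on a generic line, so they are linearly independent analytic functions of $\omega$. Each rational relation therefore holds only on a null set of $\omega$.

Choose $\theta$ at which all the earlier $a_l$ are nonzero, and insert (5) into (3). A multiset $\{n^1,\dots,n^{2p+1}\}$ contributes a positive integer multiple of
$$
g_p\,(4\pi r)^{-2p-1}e^{-r\sum\mu_{n^i}}\Big(\prod_ia_{n^i}(\theta)+o(1)\Big).
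$$
Different multisets have different exponents. At least one cubic term occurs, since $n=(n+e_k-e_l)-e_k+e_l$ when $n_k<0<n_l$. As $g_1\neq0$, we get $G_n(r\theta)\ne0$ for large $r$.

Hence $\psi_n$ does not vanish identically outside any ball, and Lemma 1 completes the step. This proves Theorem A. ∎

## 3. A balance law for each mode

From now on $V$ is admissible for (1), and $\mathcal N(u)=\sigma|u|^2u$. Constants in $\lesssim$ depend only on $V$, as does the required smallness of $\delta$. Conservation of mass and energy gives $\sup_t\|u(t)\|_{H^1}\lesssim\delta$.

Write $\langle f,h\rangle=\operatorname{Re}\int f\bar h$, and let $P_d,P_c$ be the discrete and continuous spectral projections of $H$. Let $\Sigma=\langle x\rangle^{-M}H^M$ with $M$ large and fixed. Set
$$
\mathcal X=L^4+L^\infty,\qquad \mathcal X'=L^{4/3}\cap L^1,\qquad \chi(t)=\min(t^{-3/4},t^{-3/2})\mathbf 1_{t>0}.
$$
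Hölder's inequality gives $\|f_1f_2f_3\|_{\mathcal X'}\lesssim\|f_1\|_{H^1}\|f_2\|_{H^1}\|f_3\|_{\mathcal X}$. Also $\chi*\chi\lesssim\chi$.

We use three known linear estimates.

* **(L1)** $\|e^{-itH}P_c\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$ [JSS]. By interpolation, $\|e^{-itH}P_c\|_{\mathcal X'\to\mathcal X}\lesssim\chi(|t|)$.
* **(L2)** The group $e^{-itH}P_c$ satisfies the Strichartz estimates at regularities $L^2$ and $H^1$, including the endpoint $L^2_tL^6_x$ [Ya, KT].
* **(L3)** For fixed $E>0$ and Schwartz $G,G'$, we have $\int G'e^{-itH}(H-E-i0)^{-1}P_cG=O(\langle t\rangle^{-3/2})$ for $t\ge0$. See [SW1] and [NPT, §2].

### 3.1. The profile

For $z\in\mathbb C^N$, let $\mathbf s=(|z_k|^2)_k$ and $z^n=\prod_{n_k\ge0}z_k^{n_k}\prod_{n_k<0}\bar z_k^{-n_k}$. Put
$$
Z=\Big(\sum_{m\in\mathcal R}|z^m|^2\Big)^{1/2}.
$$
We seek real frequencies $\varpi(\mathbf s)$ and a profile
$$
\Phi(z)=\sum_{n\in\mathcal I,\ \|n\|\le K}z^n\Psi_n(\mathbf s)
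$$
with real $\Psi_n\in\Sigma$. Then $\mathcal N(\Phi)=\sum_{\|n\|\le3K}z^n\mathcal N_n$, where $\mathcal N_n$ is a real polynomial in $\mathbf s$ and the $\Psi_l$.

Let $\Pi_n=P_d$ for resonant $n$, and $\Pi_n=1$ otherwise. We impose
$$
(H-n\cdot\varpi)\Psi_n+\Pi_n\mathcal N_n=0,\qquad \Pi_n\Psi_n=\Psi_n,\qquad\langle\Psi_{e_k},\phi_k\rangle=1 .
$$
At $\mathbf s=0$, $\mathcal N_n$ involves only indices $l\prec n$. The system and its linearization are therefore triangular, with invertible diagonal blocks by (H1) and (H2). The implicit function theorem gives a smooth solution for small $\mathbf s$. It satisfies $\varpi(0)=\omega$, $\Phi=\sum z_k\phi_k+O(|z|^3)$, and $\mathcal N_m(0)=G_m$ for $m\in\mathcal R$.

Define vector fields $X_k(z)=iz_ke_k$ and $X_0=-\sum\varpi_kX_k$. The residual is
$$
\mathcal T:=H\Phi+\mathcal N(\Phi)-iX_0\Phi=\sum_{\|n\|\le K,\ E_n>0}z^nP_c\mathcal N_n+\sum_{\|n\|>K}z^n\mathcal N_n. \tag{8}
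$$
Every element of $\mathcal I$ has odd length. Hence (2) gives
$$
\mathcal T=\sum_{m\in\mathcal R}z^mP_cG_m+\mathcal T_1,\qquad\|\mathcal T_1\|_\Sigma+\|X_k\mathcal T_1\|_\Sigma\lesssim|z|^2Z. \tag{9}
$$
The residual vanishes on the coordinate axes, and $Q_j(\rho)=\Phi(\rho e_j)$.

### 3.2. Modulation

By the implicit function theorem, write
$$
u=\Phi(z)+\eta,\qquad \langle i\eta,D\Phi(z)v\rangle=0\quad\text{for all }v\in\mathbb C^N.
$$
The map $u\mapsto z$ is smooth near zero in $\mathcal X$, with derivative $h\mapsto(\int h\phi_k)_k+O(\delta^2\|h\|_{\mathcal X})$. Moreover $P_d\eta=L(z)\eta$ for a smooth finite-rank operator $L(z)=O(|z|^2)$ on $\mathcal X$.

Put $y=\|\eta\|_{\mathcal X}$ and $Y=\dot z-X_0(z)$. Then
$$
i\eta_t=H\eta+\mathcal T+\mathcal N(\Phi+\eta)-\mathcal N(\Phi)-iD\Phi\,Y. \tag{10}
$$
Define
$$
\Omega(v,w)=\langle iD\Phi\,v,D\Phi\,w\rangle,\qquad\varsigma(v)=\langle\mathcal T,D\Phi\,v\rangle,\qquad F=\sigma(2\Phi|\eta|^2+\bar\Phi\eta^2+|\eta|^2\eta).
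$$
Pair (10) with $D\Phi\,v$. Differentiating (8) in $z$ and the orthogonality condition in $t$ gives
$$
\Omega(Y,v)-\langle i\eta,D^2\Phi(Y,v)\rangle=\varsigma(v)+\langle\eta,D\mathcal T\,v\rangle+\langle F,D\Phi\,v\rangle. \tag{11}
$$
Thus $Y$ is a smooth function of $(z,\eta)\in\mathbb C^N\times\mathcal X$ near zero. By (9), $|\varsigma|\lesssim|z|^2Z$, and so $|Y|\lesssim\delta^2(Z+y)$.

It follows that $f=P_c\eta$ satisfies
$$
if_t=Hf+\sum_{\mathcal R}z^mP_cG_m+P_c\mathcal E,\qquad\|\mathcal E\|_{\mathcal X'}\lesssim\delta^2(Z+y). \tag{12}
$$
Extend functions of time by zero to $t<0$, and define
$$
\ell=\|e^{-itH}f(0)\|_{\mathcal X},\qquad \ell^*=\ell+\chi*\ell+Z(0)\langle t\rangle^{-3/2},\qquad\Theta=\ell^*+\chi*Z .
$$
By (L2), $\|\ell\|_{L^2\cap L^\infty}\lesssim\|f(0)\|_{H^1}$. By (L1) and density, $\ell(t)\to0$. Duhamel's formula gives $y\lesssim\ell+\chi*Z+\delta^2\chi*y$. Iteration yields
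$$
y\lesssim\Theta,\qquad\chi*\Theta\lesssim\Theta. \tag{13}
$$

### 3.3. Actions

**Proposition 2.** *There are smooth functions $J_k(z)=\frac12|z_k|^2+O(\delta^2|z_k|^2+Z^2)$ such that*
$$
\Big|\dot J_k+\sum_{m\in\mathcal R}m_k\Gamma_m|z^m|^2\Big|\lesssim Z\ell^*+\delta^2Z(Z+\Theta)+(|z|+y)|z_k|\Theta^2. \tag{14}
$$
*Moreover $(J_k)_k=\bar J(\mathbf s)+O(Z)$, where $\bar J$ is a local diffeomorphism at $0$.*

*Proof.* Let $\alpha=\frac12\langle i\Phi,D\Phi\,\cdot\rangle$, so that $\Omega=d\alpha$. By (8), $\iota_{X_0}\Omega+\varsigma$ is the differential of the energy of $\Phi(z)$. Hence $\mathcal L_{X_0}\Omega=-d\varsigma$, where $\mathcal L$ denotes the Lie derivative.

Expand these forms in Fourier series under the torus action generated by the $X_k$. Only modes with $\|n\|\le4K$ occur. On mode $n$,
$$
\mathcal L_{X_0}=-i\,n\cdot\varpi-\sum_kd\varpi_k\wedge\iota_{X_k}.
$$
This is a pointwise operator equal to $-iE_n+O(|z|^2)$. It is invertible for $n\neq0$ by (H2).

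Denote torus averages by a bar. There is thus a real one-form $\gamma$ of mean zero with
$$
\mathcal L_{X_0}\gamma=\varsigma-\bar\varsigma,\qquad|\gamma|+|\mathcal L_{X_k}\gamma|\lesssim|z|^2Z.
$$
The form $\Omega-\bar\Omega+d\gamma$ has mean zero and is annihilated by $\mathcal L_{X_0}$. Therefore $\Omega=d(\bar\alpha-\gamma)$.

Define
$$
I_k=(\bar\alpha-\gamma)(X_k)=\tfrac12\sum_nn_k|z^n|^2\|\Psi_n\|_2^2+O(|z|^2Z|z_k|).
$$
Cartan's formula gives $dI_k=\Omega(\cdot,X_k)-\mathcal L_{X_k}\gamma$. Since $\Psi_n$ and $\mathcal N_n$ are real, $\bar\varsigma(X_k)=0$. As $[X_0,X_k]=0$, this gives $X_0I_k=-\varsigma(X_k)$.

Now use (11) with $v=X_k$. The terms $\varsigma(X_k)$ cancel, leaving
$$
\dot I_k=\langle\eta,X_k\mathcal T\rangle+\langle F,X_k\Phi\rangle+\langle i\eta,D^2\Phi(Y,X_k)\rangle-(\mathcal L_{X_k}\gamma)(Y).
$$
Up to errors allowed in (14), this is $\sum_mm_k\langle f,iz^mG_m\rangle$.

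Put $h_m=(H-E_m-i0)^{-1}P_cG_m$ and $r_m=(\partial_t+iE_m)z^m=O(\delta^2(Z+y))$. Integration by parts gives
$$
-i\int_0^te^{-i(t-t')H}P_cG_m\,z^m(t')\,dt'=-z^m(t)h_m+z^m(0)e^{-itH}h_m+\int_0^te^{-i(t-t')H}h_m\,r_m(t')\,dt'.
$$
By (12), (13) and (L3), again up to allowed errors,
$$
\dot I_k=-\sum_{m,m'\in\mathcal R}m_k\langle z^{m'}h_{m'},iz^mG_m\rangle .
$$
The diagonal terms equal $-m_k\Gamma_m|z^m|^2$. If $m\ne m'$, then $E_m\ne E_{m'}$. The corresponding term is the time derivative of $\operatorname{Re}(c\,z^{m'}\overline{z^m})$ for a constant $c$, up to $O(\delta^2Z(Z+y))$. Subtracting these expressions from $I_k$ defines $J_k$. ∎

For $0\le t_0<t_1$, put
$$
b=b_{t_0}=\ell^*+\chi*(\mathbf 1_{[0,t_0]}Z),\qquad D=\int_{t_0}^{t_1}Z^2,\qquad\varrho=\sup_{[t_0,t_1]}(|z|+y).
$$
Young's inequality and (14) give
$$
\int_{t_0}^{t_1}\Big|\dot J_k+\sum_mm_k\Gamma_m|z^m|^2\Big|\lesssim\delta^2D+\int_{t_0}^{t_1}\big(Zb+\varrho|z_k|b^2\big). \tag{15}
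$$
For $\nu\in[\omega_1,0]$, let $\Lambda_\nu=\sum(\omega_k-\nu)J_k$. Since $\sum_k(\omega_k-\nu)m_k=E_m-\nu>0$, (H3) yields a constant $c>0$ such that
$$
\Lambda_\nu(t_1)+cD\le\Lambda_\nu(t_0)+C\|b\|_{L^2(t_0,t_1)}^2. \tag{16}
$$

## 4. Resolution and openness

Take $t_0=0$ in (16). It gives $Z,\Theta\in L^2(0,\infty)$. Since $Z$ is Lipschitz in time, $Z\to0$, and hence $\Theta\to0$.

By (14), each $J_k$ converges, and so does $\mathbf s$. For $k\neq l$, some element of $\mathcal R$ is supported in $\{k,l\}$. Thus at most one $|z_k|$ has a nonzero limit.

We also have
$$
\|\mathcal N(\Phi+\eta)-\mathcal N(\Phi)\|_{W^{1,6/5}}\lesssim\delta^2\|\eta\|_{W^{1,6}}.
$$
By (10) and (L2), $\eta\in L^2_tW^{1,6}$. Hence $i\eta_t+\Delta\eta\in L^2_tW^{1,6/5}$, and $e^{-it\Delta}\eta(t)$ converges in $H^1$. This proves Theorem B(i).

Define the *level* of a solution to be $j$ if $|z_j|\to\rho>0$, and $N+1$ if $z\to0$. Put $\omega_{N+1}=0$.

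Since $b_{t_0}\le\Theta$, the norm of $b_{t_0}$ in $(L^2\cap L^\infty)(t_0,\infty)$ tends to zero as $t_0\to\infty$. For fixed $t_0$, this norm is continuous in $u_0\in H^1$.

For $j\le N$, fix $\nu\in(\omega_j,\omega_{j+1})$. The level is at most $j$ exactly when $\Lambda_\nu(\infty)<0$. By (16) with $t_0$ large, this is an open condition. In particular, the data of level $1$ form an open set.

Suppose they are not dense. In an open set avoiding them, choose a point of minimal level. We obtain:

> **(★)** There is a nonempty open set $U\subset\mathcal B_\delta$ on which the level is a constant $j\ge2$.

The rest of the paper rules out (★). Write
$$
z'=(z_k)_{k\ne j},\qquad z_>=(z_k)_{k>j},\qquad z_<=(z_k)_{k<j},\qquad q=|z'|.
$$

**Lemma 3.** *Suppose a solution has level $j$ and $q(t_0)+\|b_{t_0}\|_{(L^2\cap L^\infty)(t_0,\infty)}\le\epsilon$. Then*
$$
\sup_{t\ge t_0}\big(q+y+|\mathbf s(t)-\mathbf s(t_0)|\big)=o(1)
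$$
*as $\epsilon\to0$, uniformly in the solution and in $t_0$.*

*Proof.* We have $\Lambda_{\omega_j}(t_0)=O(\epsilon^2)$ and $\Lambda_{\omega_j}(\infty)=0$. By (16), $\int_{t_0}^\infty Z^2\lesssim\epsilon^2$. The Lipschitz bound gives $\sup_{t\ge t_0}Z=o(1)$. By (15), each $J_k$ varies by $O(\epsilon^2)$. Now use Proposition 2 and (13). ∎

## 5. The case $j\le N$ and $2\omega_j>\omega_1$

Fix a solution with data in $U$, and let $\rho$ be its limiting amplitude. Put $Q=Q_j(\rho)$, with frequency $\nu$. Let $\mathcal A$ be the time-one map of the linearization about $e^{-i\nu t}Q$ in the rotating frame, acting on real $L^2$. Then $\mathcal A(iQ)=iQ$.

By local smoothing, Rellich's theorem and Duhamel's formula, $\mathcal A-e^{i\nu}e^{i\Delta}$ is compact. The spectrum of $\mathcal A$ outside the unit disc therefore consists of isolated eigenvalues of finite multiplicity.

**The spectral radius exceeds one.** Compare [TY, NPT]; here is a proof from (15). Let $\mathcal K=\{k:2\omega_j>\omega_k\}$, which contains $1$, and let $p=\sum_{\mathcal K}|z_k|^2$.

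Consider the data $\Phi(\rho e_j+\varepsilon e_1)$. On any fixed time interval, $q=O(\varepsilon)$ and $|z_j|=\rho+O(\varepsilon)$. Also $\ell=0$, so $\|b_0\|_2\lesssim\delta^2\varepsilon$.

The only monomials $z^m$, $m\in\mathcal R$, that are linear in $z'$ are $z_j^2\bar z_k$ with $k\in\mathcal K$. Summing (15) over $\mathcal K$ gives, for small $\varepsilon$,
$$
p(t)\ge\tfrac12\varepsilon^2+c\rho^4\int_0^tp .
$$
Thus $p(t)\ge\frac12\varepsilon^2e^{c\rho^4t}$ on that interval. Since $p^{1/2}\lesssim\|u(t)-e^{-i\nu t}Q\|_2$, letting $\varepsilon\to0$ shows that $\|\mathcal A^n\|$ grows exponentially.

**A cone argument.** We can now choose a nonzero finite-rank spectral projection $P$, an equivalent norm, and numbers $1<\lambda_1<\lambda_2$, such that $\mathcal A$ expands by at least $\lambda_2$ on $\operatorname{Ran}P$ and by at most $\lambda_1$ on $\ker P$. In particular $P(iQ)=0$.

Given $\epsilon>0$, Lemma 3 provides $T_0$ and a nonempty open $U'\subset U$ such that every solution from $U'$ satisfies
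$$
\|u-e^{i\theta}Q\|_{\mathcal X}+|\dot\theta+\nu|\le\epsilon\quad(t\ge T_0),\qquad\theta=\arg z_j. \tag{17}
$$
For two such solutions, set $v_n=\big(e^{-i\theta}(\tilde u-u)\big)(T_0+n)$.

On bounded sets of $H^1$, smallness in $\mathcal X$ or in $L^2$ implies smallness in $L^4$. The $L^{8/3}_tL^4_x$ Strichartz estimate on unit intervals therefore gives
$$
\|v_{n+1}-\mathcal Av_n\|_2\le o(1)\|v_n\|_2\qquad\text{as }\epsilon+\|v_n\|_2\to0.
$$
Fix a small $\epsilon_1$, and then a much smaller $\epsilon$. While $\|v_n\|_2\le\epsilon_1$, the cone $\|(1-P)v\|<\|Pv\|$ is preserved, and $\|Pv_n\|$ grows geometrically.

The time-$T_0$ flow is open in $H^1$, and $H^1$ is dense in $L^2$. So we can choose $\tilde u$ with $v_0$ arbitrarily small and in this cone. For some $n$ we then have $\|Pv_n\|_2\simeq\|v_n\|_2\simeq\epsilon_1$, with constants depending on $Q$.

On the other hand, (17) gives $v_n=(e^{i\vartheta}-1)Q+v'$, where $\|v'\|_{\mathcal X}\le2\epsilon$, $\|v'\|_2\lesssim1$ and $|\vartheta|\le\pi$. Pairing with $Q$ shows that $|\vartheta|\le C_Q\epsilon_1$. Since $P$ has finite rank, $Pv'\to0$ uniformly as $\epsilon\to0$. Using $P(iQ)=0$, we get
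$$
\|Pv_n\|_2\le C_Q\epsilon_1^2+o(1).
$$
This contradicts $\|Pv_n\|_2\simeq\epsilon_1$, so (★) fails in this case.

## 6. The remaining excited states and the vacuum

By (H2), it remains to treat the cases $j=N+1$, and $2\le j\le N$ with $2\omega_j<\omega_1$. Every monomial in (8) is now at least quadratic in $z'$. Hence
$$
Z\lesssim\delta q^2,\qquad\|\mathcal T\|_\Sigma\lesssim q^2,\qquad\|D\mathcal T\|_\Sigma\lesssim q,\qquad|Y|\lesssim q^2+y^2. \tag{18}
$$

### 6.1. Upper modes control lower modes

**Lemma 4.** *Let $0\le t_0<t_1\le\infty$. Suppose that $b_{t_0}\le b'+b''$ on $(t_0,t_1)$, with $\|b'\|_1\le1$. With all norms taken on this interval, put*
$$
A=\sup q,\qquad\beta=\varrho\|b_{t_0}\|_2^2+\|b''\|_2 .
$$
*Then*
$$
\sup|z_>|^2\lesssim|z_>(t_0)|^2+\delta A^2+A\beta+\beta^2. \tag{19}
$$
*If $t_1=\infty$ and the solution has level $j$, then*
$$
A+D^{1/2}\lesssim|z_>(t_0)|+\beta. \tag{20}
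$$

*Proof.* For $k\neq j$ we have $J_k=\frac12|z_k|^2+O(\delta^2A^2)$. By (18), the right side of (15) is
$$
O(\delta^2D+\delta A^2+D^{1/2}\beta+A\beta).
$$
Summing with weights $\omega_k-\omega_j$ gives $D\lesssim A^2+\beta^2$. These errors are therefore $O(\delta A^2+A\beta+\beta^2)$.

In any $m\in\mathcal R$, all negative entries precede all positive entries. Otherwise $m_k>0>m_l$ with $k<l$, and $m-e_k+e_l\prec m$ would be resonant. Thus
$$
m=e_l+\sum_i(e_{l_i}-e_{k_i}),\qquad l_i>k_i,\quad l=\max\operatorname{supp}m.
$$
It follows that $\sum m_k\varphi(\omega_k)\ge\varphi(\omega_l)$ for every nondecreasing $\varphi$. Consequently
$$
\sum_{k>j}(\omega_k-\omega_j)m_k\ge0,\qquad\sum_{k<j}(\omega_k-\omega_j)m_k\ge0.
$$
For the second inequality when $l<j$, note that the sum equals $E_m-\omega_j$.

Up to the errors above, $\sum_{k>j}(\omega_k-\omega_j)J_k$ is thus nonincreasing, and $\sum_{k<j}(\omega_j-\omega_k)J_k$ is nondecreasing. The first statement gives (19). At level $j$, the second gives $\sup|z_<|^2\lesssim\delta A^2+A\beta+\beta^2$. Add the two bounds and absorb the terms in $A$ to obtain (20). ∎

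### 6.2. Exciting the upper modes

Suppose $j<N$. For $w\in P_cL^2$ and $k>j$, define
$$
\mathsf B_k(w)=-2i\sigma\int_{\mathbb R}e^{i(\omega_k-\omega_j)t}\int|e^{-itH}w|^2\phi_j\phi_k\,dx\,dt .
$$
This is a bounded quadratic form by (L2). Let $\mathbb B$ be the closed unit ball of $\mathbb C^{N-j}$.

**Lemma 5.** *There is a continuous map $\mathbb B\ni\zeta\mapsto w_\zeta\in P_cH^1$, independent of $\delta$, such that*
$$
|\mathsf B(w_\zeta)-\zeta|\le\tfrac18,\qquad\|e^{-itH}w_\zeta\|_{\mathcal X}\lesssim\langle t\rangle^{-3/2}\quad(t\in\mathbb R).
$$

*Proof.* We first show that $\mathsf B_k\not\equiv0$. Let $e(x,p)$ be the distorted plane waves. If $\mathsf B_k\equiv0$, polarization gives
$$
\int\phi_j\phi_k\,e(x,p)\overline{e(x,p')}\,dx=0\qquad\text{whenever }|p|^2-|p'|^2=\omega_k-\omega_j,\ p'\ne0.
$$
Fix $p-p'\ne0$ and let $|p|\to\infty$ on this set. The high-energy resolvent bound [Ag] gives $\|\langle x\rangle^{-2}(e(x,p)-e^{ip\cdot x})\|_2\to0$. Hence $\widehat{\phi_j\phi_k}=0$, contradicting unique continuation.

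So we can choose a Schwartz function $w\in P_cL^2$ with every $\mathsf B_k(w)\ne0$. Consider the curve
$$
c(\tau)=\mathsf B(e^{i\tau H}w)=\big(e^{i(\omega_k-\omega_j)\tau}\mathsf B_k(w)\big)_{k>j}.
$$
Every nonzero real linear functional of $c$ is a nonzero trigonometric polynomial of mean zero. Thus $0$ is interior to the convex hull of finitely many points $c(\tau_l)$. There are then continuous $d_l(\zeta)\ge0$ with $\zeta=\sum d_l(\zeta)c(\tau_l)$.

By almost periodicity, we can move the $\tau_l$ arbitrarily far apart while changing the $c(\tau_l)$ arbitrarily little. Put $w_\zeta=\sum d_l(\zeta)^{1/2}e^{i\tau_lH}w$. The cross terms in $\mathsf B(w_\zeta)$ are small by (L1). ∎

If $j\ge N$, set $\mathbb B=\{0\}$ and $w_0=0$.

### 6.3. A rapidly converging solution

**Proposition 6.** *Under (★), some solution with data in $U$ satisfies $q=O(t^{-2})$ and $\ell+y=O(t^{-3/2})$.*

*Proof.* Fix a Schwartz function $u_0\in U$. Let $\rho$ be its limiting amplitude if $j\le N$, and put $\rho=1$ if $j=N+1$.

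We choose parameters in the following order: $S$ large, $r$ small, $T_0$ large, $T$ large. Put
$$
\kappa=\rho r^2,\qquad s=t-T,\qquad t_*=T+S.
$$
Let $u^\zeta$ be the solution with data $u_0+re^{iTH}w_\zeta$. For small $r$ these data lie in $U$, uniformly in $T$ and $\zeta$. All estimates below are uniform in $\zeta$.

**Step 1: preliminary bounds.** For $u^\zeta$ we have
$$
\ell^*\le C_{u_0}\langle t\rangle^{-3/2}+Cr\langle s\rangle^{-3/2}.
$$
By Duhamel's formula and Gronwall's inequality, $u^\zeta$ converges to the unperturbed solution in $C([0,T_0];\mathcal X)$ as $T\to\infty$. We can therefore arrange $q(T_0)\le r^3$ and
$$
b_{T_0}\le Cr\langle s\rangle^{-3/2}+b'',\qquad\|b''\|_{(L^2\cap L^\infty)(T_0,\infty)}\le r^3,\qquad b''\le C_{u_0,T_0}\langle t\rangle^{-3/2}.
$$
By Lemma 3, $\varrho\le2\rho$ on $[T_0,\infty)$. If $j\le N$, then also $|z_j|=\rho+o(1)$ there as $r\to0$.

Apply (20) on $[T_0,\infty)$ and then (19) on $[T_0,T-S]$. This gives
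$$
\sup_{t\ge T_0}q+\|Z\|_{L^2(T_0,\infty)}\lesssim\kappa,\qquad|z_>(T-S)|\lesssim(\delta^{1/2}+S^{-1})\kappa. \tag{21}
$$

**Step 2: the effect of the incoming wave.** Suppose $j<N$. Put $v(s)=e^{-isH}w_\zeta$ and $\theta=\arg z_j$. For $|s|\le S$, (12), (13) and (21) give
$$
\|\eta-rv\|_{\mathcal X}\lesssim\delta^2r\langle s\rangle^{-3/2}+r^3 .
$$
Also $\theta(t)=\theta(T)-\omega_js+O(\delta^2|s|)$.

For $k>j$, let $\xi_k=e^{-i\theta}z_k$ and $\lambda_k=(\varpi_k-\varpi_j)(\rho^2e_j)=\omega_k-\omega_j+O(\delta^2)$. By (11) and (18),
$$
\dot\xi_k+i\lambda_k\xi_k=-i\sigma\kappa\int\big(2|v|^2+e^{-2i\theta}v^2\big)\phi_j\phi_k\,dx+O(\delta^2\kappa\langle s\rangle^{-3})+o(r^2).
$$
The function $v$ contains only frequencies $e^{-i\lambda s}$ with $\lambda\ge0$, while $\omega_k+\omega_j<0$. Hence
$$
\int_{\mathbb R}e^{i(\omega_k+\omega_j)s}\int v^2\phi_j\phi_k\,dx\,ds=0.
$$
Integrate the equation for $\xi_k$ over $|s|\le S$. Since $\int|s|\langle s\rangle^{-3}ds<\infty$,
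$$
e^{i\lambda_kS}\xi_k(t_*)-e^{-i\lambda_kS}\xi_k(T-S)=\kappa\big(\mathsf B_k(w_\zeta)+O(\delta^2+S^{-2})\big)+o(r^2).
$$
Set $\Xi(t)=(e^{i\lambda_kS}\xi_k(t))_{k>j}$. By (21) and Lemma 5,
$$
|\Xi(t_*)-\kappa\zeta|\le\kappa/2. \tag{22}
$$

**Step 3: a barrier.** Return to all the cases of this section. For $t\ge t_*$, put
$$
h=\Big(\frac{T}{st}\Big)^{1/2},\qquad\mu=s^{-1/2}h,\qquad a=\tfrac14\kappa S^{1/2}.
$$
These functions satisfy
$$
s^{-1}\lesssim h,\qquad h^2\le\mu\le s^{-1},\qquad\|\mu\|_{L^2(t,\infty)}\le h(t),\qquad-\partial_th^2\ge h^2/s .
$$
Let $J'=2\sum_{k\ne j}J_k=(1+O(\delta^2))q^2$, and define
$$
\tau(\zeta)=\inf\{t\ge t_*:J'(t)\ge a^2h(t)^2\}.
$$
We claim that, for all $t\ge t_*$,
$$
\ell^*+\chi*(\mathbf 1_{[0,\tau]}Z)\lesssim rs^{-3/2}+r^2\mu. \tag{23}
$$
The contribution of $b''$ is at most $r^2\mu$ for large $T$, since $t^{-3/2}\le T^{-1/2}\mu$.

Next consider the contribution of $Z$ on $[T_0,t_*]$. For $s\le2S$, it is $O(r^4)$. For $s\ge2S$, Cauchy–Schwarz and (21) bound it by $Cr^2\min(s^{-1},T^{1/2}s^{-3/2})$. Both bounds are $O(r^2\mu)$.

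Finally, $Z\lesssim a^2h^2\le r^2h^2$ on $[t_*,\tau)$. Splitting the convolution at time $T+s/2$ gives
$$
\chi*(\mathbf 1_{[t_*,\infty)}h^2)\lesssim h^2+s^{-3/2}\min(s,T)^{1/2}\lesssim\mu.
$$
This proves (23).

**Step 4: shooting.** Suppose $\tau(\zeta)<\infty$ for every $\zeta$. Apply (20) on $[\tau,\infty)$ with the splitting (23). It gives
$$
ah(\tau)\lesssim q(\tau)\lesssim|z_>(\tau)|+r^2h(\tau).
$$
The ratio $r^2/a=4/(\rho S^{1/2})$ is small, so $z_>(\tau)\ne0$. For $j\ge N$ this is already a contradiction.

Suppose $j<N$. If $J'(\tau)=a^2h(\tau)^2$, then (23) gives $q^2+\Theta\lesssim r/s$ and $\Theta^2\lesssim r^2h/s$ at time $\tau$. By (14),
$$
|\dot J'|\lesssim q^2(q^2+\Theta)+q\Theta^2\lesssim\Big(r+\frac{r^2}a\Big)\frac{a^2h^2}s . \tag{24}
$$
Hence $J'-a^2h^2$ crosses zero with positive derivative. If instead $J'(t_*)>a^2h(t_*)^2$, then $\tau=t_*$ for all nearby $\zeta$. So $\tau$ is continuous on $\mathbb B$.

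On $\partial\mathbb B$, (22) forces $\tau=t_*$. The map $\zeta\mapsto\Xi(\tau(\zeta))$ is thus continuous and nowhere zero on $\mathbb B$, and lies within $\kappa/2$ of $\kappa\zeta$ on $\partial\mathbb B$. This contradicts Brouwer's theorem.

Therefore $\tau(\zeta)=\infty$ for some $\zeta$. For this solution $q=O(t^{-1})$, so $Z=O(t^{-2})$ and $\Theta=O(t^{-3/2})$. The first inequality in (24) holds at all times. Integrating it from infinity, with $A(t)=\sup_{t'\ge t}q(t')$, gives
$$
A(t)^2\le C\big(t^{-1/2}A(t)^2+t^{-2}A(t)\big).
$$
Thus $q=O(t^{-2})$. ∎

### 6.4. Destabilizing the rapid solution

Let $u$ be the solution given by Proposition 6. Choose $t_0$ large and then $\varepsilon>0$ small. Let $\tilde u$ solve (1) with
$$
\tilde u(t_0)=u(t_0)+\varepsilon\phi_1 .
$$
For small $\varepsilon$ we have $\tilde u(0)\in U$, so $\tilde u$ has level $j$. Put $t_1=\varepsilon^{-3/5}$. Below, $o(\varepsilon)$ denotes a quantity that is an arbitrarily small multiple of $\varepsilon$ under this order of choices.

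Set
$$
d_0=|\tilde z-z|,\qquad d_1=|\tilde z'-z'|+\|\tilde\eta-\eta\|_{\mathcal X},\qquad d_2=|\tilde{\mathbf s}-\mathbf s|.
$$
At time $t_0$ we have $\tilde z-z=\varepsilon(e_1+O(\delta^2))$ and $\|\tilde\eta-\eta\|_\Sigma\lesssim\varepsilon$. We claim that, for a constant $L$ depending only on $V$,
$$
d_1+d_2\le L\varepsilon,\qquad d_0\le L\varepsilon t\qquad(t_0\le t\le t_1). \tag{25}
$$

Assume (25) on an initial subinterval. By (18), the smooth maps $Y$ and $\mathcal T$ vanish to second order on $\{z'=0,\ \eta=0\}$. Therefore
$$
\begin{aligned}
|\tilde Y-Y|+\|\tilde{\mathcal T}-\mathcal T\|_\Sigma+d_0|Y|&\lesssim(q+y+d_1)d_1+(q+y)^2d_0\\
&\le C_{u,L}(\varepsilon t^{-3/2}+\varepsilon^2).
\end{aligned}
$$
Both the supremum and the integral of the last expression over $[t_0,t_1]$ are $o(\varepsilon)$. Also $d_0y\le C_{u,L}\varepsilon t_0^{-1/2}=o(\varepsilon)$.

The equation $\dot z_k=-i\varpi_kz_k+Y_k$ gives
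$$
|\dot d_2|\lesssim|\tilde Y-Y|+d_0|Y|,\qquad\big|\partial_t|\tilde z_k-z_k|\big|\lesssim d_2|z_k|+|\tilde Y-Y|.
$$
Thus $d_2\lesssim\varepsilon$ and $d_0\lesssim\varepsilon t$. Since $q=O(t^{-2})$, each $|\tilde z_k-z_k|$ with $k\ne j$ changes by only $o(\varepsilon)$.

The difference of the terms $\mathcal N(\Phi+\eta)-\mathcal N(\Phi)$ in (10) is $O(\delta^2\|\tilde\eta-\eta\|_{\mathcal X}+d_0y)$ in $\mathcal X'$. The same bound holds for $P_d(\tilde\eta-\eta)$. Since $\chi\in L^1$, Duhamel's formula gives $\sup\|\tilde\eta-\eta\|_{\mathcal X}\lesssim\varepsilon$.

These constants do not depend on $L$, so (25) follows by continuity. As $q(t_1)=O(\varepsilon^{6/5})$, we obtain
$$
|\tilde z_1(t_1)|\ge\varepsilon/2,\qquad|\tilde z_>(t_1)|\lesssim\delta^2\varepsilon. \tag{26}
$$

Finally, apply Lemma 4 to $\tilde u$ on $[t_1,\infty)$, taking $t_0$ as the origin of time in the definitions of $\ell$ and $b$. By (12) and (L1), the corresponding $\tilde\ell^*$ is at most $C_{u,t_0}\langle t-t_0\rangle^{-3/2}$. By (18) and (25), $\tilde Z\le C_u(t^{-4}+\varepsilon^2)$ on $[t_0,t_1]$. Hence, with norms on $(t_1,\infty)$,
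$$
\|\tilde b\|_1\le C_{u,t_0}(t_1^{-1/2}+\varepsilon^2t_1)\le1,\qquad\|\tilde b\|_2^2\le C_{u,t_0}(t_1^{-2}+\varepsilon^4t_1)=o(\varepsilon).
$$
We may take $b''=0$ in Lemma 4. Then (20) and (26) give
$$
\varepsilon/2\le C\delta^2\varepsilon+o(\varepsilon),
$$
where $C$ depends only on $V$. This is false for small $\delta$.

Thus (★) is impossible in every case, and Theorem B is proved. ∎
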